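\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
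\newtheorem{numpar}{}[subsection]
\newenvironment{npar}[1]{\begin{numpar}\textbf{#1.}}{\end{numpar}}
\numberwithin{equation}{section}

\begin{document}

\title{Special points and Roth's Theorem for periods of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the theorems of Roth and Schmidt for the periods of K3 surfaces over number fields, and more generally of abelian motives of K3 type. If the transcendental lattice has rank $r$, algebraic de Rham classes approximate the span of $k$ transcendental cycles with exponent at most $1+k/r$, which is Dirichlet's exponent. For instance, if $\mathsf K,\mathsf E$ are the complete elliptic integrals with a rational parameter in $(0,1)$ other than $1/2$, then $\pi,\mathsf K^2,\mathsf K\mathsf E,\mathsf E^2$ have the best possible exponent of linear independence. The proof applies the Product Formula to an interpolation determinant supported on a Hecke orbit in a Shimura variety of large dimension.
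\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Roth's Theorem says that an irrational algebraic number has the same exponent of rational approximation as almost every real number. Schmidt \cite{Sch} extended it to linear forms: if $1,\theta_1,\dots,\theta_r$ are real algebraic numbers, linearly independent over $\Q$, then
\begin{equation}\label{eq:Schmidt}
|a_0+a_1\theta_1+\dots+a_r\theta_r|\gg_\eps \max_i|a_i|^{-r-\eps}\qquad(a\in\Z^{r+1}\setminus\{0\}).
\end{equation}
Maculan \cite{Mac} arranged the proof of Roth's Theorem around a single global inequality. Its inputs are a bound for a height, a bound for local terms which measure the quality of the approximations, and a purely geometric non-vanishing statement, supplied by Dyson's Lemma. It is natural to ask which transcendental targets can be treated along these lines. The first candidates are periods.

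A first answer was given in 2026 by OpenAI \cite{OA1}, with the proof that $\pi$ has irrationality exponent $2$. The method was extended to logarithms of rational numbers by Liu, Jiang and Zhang \cite{LJZ} and by Chudnovsky \cite{Chu1}, who also obtained \eqref{eq:Schmidt} for such logarithms \cite{Chu2}. These numbers are integrals of $1$-forms. The proofs use the group law of $\mathbf G_m$ to turn one approximation into many interpolation points.

Periods of $2$-forms come with no group law. For K3 surfaces, W\"ustholz's analytic subgroup theorem and the Kuga--Satake construction show that a non-zero transcendental cycle is never \emph{equal} to an algebraic de Rham class. This is due to Bost and Charles \cite{BC}, and to Kreutz, Shen and Vial \cite{KSV} for cycles with algebraic coefficients. Very general results on algebraic relations among periods have recently been announced in \cite{OA2}. I know them only through their applications, such as \cite{Xia}, which concern exact relations, and they are not used here. To my knowledge \eqref{eq:Schmidt} was not known for the periods of any K3 surface.

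In this article we determine how \emph{close} a de Rham class can be to a transcendental cycle. The result (Theorem \ref{thm:Roth}) holds for every K3 surface over a number field, with or without complex multiplication, and its exponent is optimal. Like Roth's Theorem it is ineffective. It concerns the whole vector of periods along a cycle, and it does not show that a single period has irrationality exponent $2$.

The substitute for the group law is as follows. Add to the transcendental lattice $M$, of rank $r$, a trivial Hodge structure, so as to get a lattice $L$ of large rank $N$. A similitude $\iota\colon M\to L$ defines a point of the Shimura variety of $L$ which has the same periods as $M$ and has small height. Given $\gamma\in M$, consider the vectors
$$v=\iota(\gamma)+u,\qquad u\perp\iota(M).$$
There are about $R^{(r+1)N}$ pairs $(\iota,u)$ of size $R$, but only about $R^N$ vectors $v$. The same is true after any Galois conjugation. If $\gamma$ is replaced by a nearby de Rham class, we thus obtain many algebraic points which, at every archimedean place, lie near few horizontal sections of the Gauss--Manin connection. The exponent $(r+1)/r$ comes from this count.

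Several other ideas are borrowed. The use of Laurent's interpolation determinants \cite{Lau} with weighted simplices of monomials and jets, the truncation of horizontal sections, and the deduction of interpolation from an inequality for curves follow \cite{OA1}. Our proof of that inequality adapts Faltings' Product Theorem \cite{Fal91} to a flat bundle, in the spirit of Nakamaye's proof of Dyson's Lemma \cite{Nak} and of Philippon's zero estimates \cite{Phi}. Isogenies as a source of points of small height appear in \cite{BDGP}, and the arithmetic of the Gauss--Manin connection is the basis of \cite{And89}.

The paper is organized as follows. Section \ref{sec:statements} states the results and reduces them to a statement on finitely many approximations, the Main Theorem. Section \ref{sec:special} constructs the points. In Section \ref{sec:main} we define the determinant and prove the Main Theorem, admitting two upper bounds and an Interpolation Theorem. The bounds are proved in Sections \ref{sec:finite} and \ref{sec:arch}, and the Interpolation Theorem in Section \ref{sec:interp}.

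\subsection*{Conventions}
For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. Norms of tuples are sup norms, and $h$ is the absolute logarithmic height. For a multi-index $\alpha$, $|\alpha|$ is the sum of the entries.

Motives are motives for absolute Hodge cycles \cite[II]{DMOS}. A motive over $K$ is \emph{abelian} if over $\overline K$ it lies in the Tannakian category generated by abelian varieties. We use Deligne's theorem \cite[I.2.9, I.2.11, II.6.25]{DMOS} in the following form. Over an algebraically closed subfield of $\C$, every morphism between the Hodge structures of two abelian motives comes from a morphism of motives. It therefore has compatible de Rham and \'etale realizations, and a Betti realization for each complex embedding.

\section{Statement of the results}\label{sec:statements}

\subsection{Roth's Theorem for periods}

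\begin{npar}{Motives of K3 type}
An abelian motive $M$ of rank $r$ over a number field $K$ is \emph{of K3 type} if it has weight $0$, Hodge numbers $h^{1,-1}=h^{-1,1}=1$ and $h^{0,0}=r-2$, and no non-zero Hodge class. Its Hodge structure is then irreducible.

The transcendental part of $h^2(X)(1)$ is of K3 type when $X$ is a K3 surface, an abelian surface, or a hyperk\"ahler variety with $b_2>3$. So is that of $h^4(X)(2)$ for a smooth cubic fourfold \cite{Del72,And96}.
\end{npar}

\begin{npar}{Height and proximity}
Fix a basis of the $K$-vector space $M_\dR$. For $\sigma\colon K\to\C$, let $M_\sigma\subset M_\dR\otimes_\sigma\C=\C^r$ be the rational Betti realization. Fix $k\ge0$ and, for each $\sigma$, arbitrary \emph{targets}
$$\gamma_{\sigma,1},\dots,\gamma_{\sigma,k}\in M_\sigma.$$
For a non-zero vector $P=(b,\xi)\in K^k\oplus M_\dR$, let $h(P)$ be its projective height, and put
$$\prox_\sigma(P)=\log^+\frac{\|\sigma(P)\|}{\|\sigma(\xi)-\sum_i\sigma(b_i)\gamma_{\sigma,i}\|}\in[0,\infty].$$

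\begin{theorem}\label{thm:Roth}
Let $M$ be of K3 type and of rank $r$, and let $\kappa>1+k/r$. There are only finitely many points $P=(b:\xi)\in\PP(K^k\oplus M_\dR)$ with $\xi\neq0$ such that
$$\frac1{[K:\Q]}\sum_{\sigma\colon K\to\C}\prox_\sigma(P)\ge\kappa\,h(P).$$
\end{theorem}
\end{npar}

\begin{npar}{Linear forms in periods}
Over $\Q$ the theorem takes a familiar shape.

\begin{cor}\label{cor:Q}
Let $M$ be of K3 type over $\Q$. Let $\gamma_1,\dots,\gamma_k$ be linearly independent Betti classes whose coordinates in $M_\dR$ form the columns of a matrix $\Theta$ or $\Theta/\sqrt{-1}$, with $\Theta$ real. For $\eps>0$, $b\in\Z^k\setminus\{0\}$ and $a\in\Z^r\setminus\{0\}$,
$$\operatorname{dist}(\Theta b,\Z^r)\gg\|b\|^{-k/r-\eps},\qquad\operatorname{dist}({}^t\Theta a,\Z^k)\gg\|a\|^{-r/k-\eps},$$
with constants depending on $\Theta$ and $\eps$.
\end{cor}

\begin{proof}
In the first case apply Theorem \ref{thm:Roth} to the points $(b:p)$ with $p\in\Z^r$. In the second, apply it over $\Q(\sqrt{-1})$ to $(b:p/\sqrt{-1})$, with targets $\gamma_i$ at one embedding and $-\gamma_i$ at the other. This gives the first inequality, provided that $\Theta b\notin\Z^r$. Now $M$ embeds in $\End h_1(A)$ for an abelian variety $A$ (see \ref{par:Shimura}). By W\"ustholz's theorem, a Betti class in $\End h_1(A)$ which is algebraic in de Rham cohomology is a Hodge class \cite{BC}. Hence $\Theta b\notin\Z^r$. The second inequality follows by Khintchine's transference principle \cite[Ch.~V]{Cas}.
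\end{proof}

By Dirichlet's theorem, neither exponent can be improved. In particular the bound $1+k/r$ in Theorem \ref{thm:Roth} is optimal.

\begin{cor}
Let $X$ be a K3 surface over $\Q$ of geometric Picard number $22-r$. Let $\eta_1,\dots,\eta_r$ be a basis of the transcendental part of $H^2_\dR(X/\Q)$. Let $\gamma$ be a non-zero transcendental cycle invariant under complex conjugation. Then, for $a\in\Z^{r+1}\setminus\{0\}$,
$$\Big|a_0\pi+a_1\int_\gamma\eta_1+\dots+a_r\int_\gamma\eta_r\Big|\gg\|a\|^{-r-\eps}.$$
\end{cor}

\begin{proof}
The integrals are real, and the coordinates of $\gamma$ in the basis dual to $(\eta_l)$ are $\int_\gamma\eta_l/(2\pi\sqrt{-1})$.
\end{proof}

For $z\in\Q\cap(0,1)$, consider the curve $E_z\colon y^2=x(1-x)(1-zx)$ and the complete elliptic integrals $\mathsf K=\frac12\int_0^1dx/y$ and $\mathsf E=\frac12\int_0^1(1-zx)\,dx/y$.

\begin{cor}
For $\eps>0$ and non-zero integer vectors $a$, the following hold.
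\begin{enumerate}
\item If $z\ne1/2$, then $|a_0\pi+a_1\mathsf K^2+a_2\mathsf K\mathsf E+a_3\mathsf E^2|\gg\|a\|^{-3-\eps}$.
\item If $E_{z_1}$ and $E_{z_2}$ are not isogenous over $\overline\Q$, then
$$|a_0\pi+a_1\mathsf K_1\mathsf K_2+a_2\mathsf K_1\mathsf E_2+a_3\mathsf E_1\mathsf K_2+a_4\mathsf E_1\mathsf E_2|\gg\|a\|^{-4-\eps}.$$
\item If $\varpi=\Gamma(1/4)^4/\pi^2$, then $|a_0+a_1\varpi+a_2\varpi^2|\gg\|a\|^{-2-\eps}$.
\end{enumerate}
\end{cor}

\begin{proof}
If $E_z$ has complex multiplication, its $j$-invariant is an integer. Then $z$ and $1-z$ are powers of $2$, so $z=1/2$. For (1) and (2) apply Corollary \ref{cor:Q} to $\operatorname{Sym}^2h^1(E_z)(1)$ and $h^1(E_{z_1})\otimes h^1(E_{z_2})(1)$, with the product of the real cycles. For $z=1/2$ the transcendental part of the first motive has rank $2$. The corresponding entries of $\Theta$ are rational multiples of $\mathsf K^2/\pi=\varpi/16$ and $(2\mathsf E-\mathsf K)^2/\pi=4/\varpi$. This gives (3).
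\end{proof}
\end{npar}

\subsection{The Main Theorem}

\begin{npar}{Statement}
We call $P=(b,\xi)$ \emph{$R$-free} if $\xi\ne0$ and $\sum c_ib_i\ne0$ for all non-zero $c\in\Z^k$ with $\|c\|\le2R$.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $k\ge1$, and let $\kappa_\sigma\ge0$ be real numbers whose mean $\kappa$ over the embeddings of $K$ exceeds $1+k/r$. There are $m$, $R$ and $\lambda$ with the following property. If $w_1,\dots,w_m$ are integers with $w_1\ge\lambda$ and $w_{j+1}\ge\lambda w_j$, there are no $R$-free vectors $P_1,\dots,P_m$ such that
$$h(P_j)\le w_j,\qquad\prox_\sigma(P_j)\ge\kappa_\sigma w_j\qquad\text{for all $j$ and $\sigma$}.$$
\end{theorem}

To prove this we may enlarge $K$, giving to each embedding the targets and the number $\kappa_\sigma$ of its restriction.
\end{npar}

\begin{npar}{From the Main Theorem to Theorem \ref{thm:Roth}}
We use induction on $k$. For $k=0$ the proximities vanish, and Northcott's theorem applies.

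Let $k\ge1$, and suppose that there is an infinite sequence of solutions. Their heights tend to infinity. Only finitely many satisfy a given rational relation $\sum c_ib_i=0$. Indeed, eliminating one $b_i$ gives a problem with $k-1$ targets, and changes heights and proximities by $O(1)$. So for each $R$ almost all the solutions are $R$-free.

Put $w=\lceil h(P)\rceil$, and pass to a subsequence on which each $\prox_\sigma(P)/w$ converges in $[0,\infty]$. We can then choose $\kappa_\sigma\geq 0$, with mean larger than $1+k/r$, such that $\prox_\sigma(P)\ge\kappa_\sigma w$ for almost all terms. A choice of $m$ terms with rapidly increasing heights contradicts the Main Theorem. \qed
\end{npar}

\section{Special points on orthogonal Shimura varieties}\label{sec:special}

Put $c_0=r^2(2r+3)+2kr+1$. Fix an integer $N\ge2c_0$, and let $n=N-2$. In this section the constants $c,C>0$ do not depend on the large integer $R$.

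\subsection{The Shimura variety}

\begin{npar}{The lattice}\label{par:lattice}
Fix an inclusion $\overline K\subset\C$, and let $M_B$ be the corresponding Betti realization. Let $\omega$ span $M_B^{1,-1}$. No non-zero rational linear form vanishes on $\omega$. Let $q$ be a polarization of $M$, viewed as a quadratic form of signature $(r-2,2)$.

For each embedding $\sigma$ of $K$, complete the targets to a finite generating set of $M_\sigma$. An extension of $\sigma$ to $\overline K$ identifies $M_\sigma\otimes\A_f$ with the \'etale realization, hence with $M_B\otimes\A_f$. As the extension varies, the images of our generators fill finitely many Galois orbits, which are compact. So we can choose a lattice $M_\Z\subset M_B$, with an orthogonal basis, such that $M_\Z\otimes\widehat\Z$ contains all these images. We scale $q$ so that $q=\sum q_ix_i^2$ with $q_i\in\Z$, and we put
$$L=M_\Z\oplus\Z^{N-r}=\Z^N,\qquad Q=q\oplus(\text{sum of squares}),\qquad V=L\otimes\Q.$$
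\end{npar}

\begin{npar}{The family of motives}\label{par:Shimura}
Let $\cD$ be the component containing $x_0=[\omega]$ of the period domain of $(V,Q)$. It has dimension $n$. We use the following facts about the Shimura variety of $\operatorname{GSpin}(V)$ at a small neat level \cite{Del72}, \cite[\S3]{MP}.

It is smooth and quasi-projective over $\Q$. It carries the Kuga--Satake abelian scheme $A$, a vector bundle $\cV$ with connection which is a horizontal direct summand of $\End H^1_\dR(A)$, and an \'etale $\widehat\Z$-local system with fibre $L\otimes\widehat\Z$. At a point $x$, the last two are realizations of an abelian motive $V_x\subset\End h_1(A_x)$ with a quadratic form $Q$. Each complex component is an arithmetic quotient of $\cD$, on which the Betti realization is the tautological variation of Hodge structure on a lattice of $V$.

Suppose that the Hodge structure of $V_x$ is isomorphic to $M_B\oplus\Q^{N-r}$. By Deligne's theorem, the same holds for the conjugates of $x$ under $\operatorname{Aut}(\C/K)$. There are only countably many such points, so $x$ is algebraic. This applies to $x_0$. Let $S$ be the component through $x_0$. We enlarge $K$ so that $S$, $x_0$, $q$ and the choices of the next paragraph are defined over $K$.
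\end{npar}

\begin{npar}{An affine chart}
Let $\cL$ be the Hodge line bundle of $A$, with its natural metric.

\begin{lem}\label{lem:chart}
There is a section $f$ of a power of $\cL$ such that $U=\{f\neq0\}$ is an affine neighbourhood of $x_0$ in $S$, and there is a closed embedding $y\colon U\to\A^l$, with the following properties.
\begin{enumerate}
\item The functions $y_1,\dots,y_n$ are \'etale coordinates, and $\cV$ and $H^1_\dR(A)$ are trivial on $U$.
\item The sections $f$ and $fy_i$ are regular and of bounded norm on each $S_\sigma(\C)$. On $U_\sigma(\C)$ we have $\|f(x)\|\ge(2+\|y(x)\|)^{-C}$.
\item For $x\in U(\overline K)$ we have $h(1:y(x))\le C\max\{1,h_F(A_x)\}$, where $h_F$ is the stable Faltings height.
\end{enumerate}
\end{lem}

\begin{proof}
By Zarhin's trick, $(A\times A^\vee)^4$ defines a quasi-finite map from $S$ to a moduli space of principally polarized abelian varieties. Let $S^*\supset S$ be the normalization in $S$ of the Satake compactification. A power of $\cL$ extends to an ample bundle on $S^*$. Choose an open set $U'\ni x_0$ on which (1) holds. Choose $f$ vanishing on $S^*\setminus U'$ but not at $x_0$, and complete the \'etale coordinates to generators of $K[U]$. After replacing $f$ by a power, each $fy_i$ is regular on $S^*$ and vanishes wherever $f$ does.

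By Faltings \cite{Fal83}, \cite[V.4]{FC}, the metric has logarithmic singularities along the boundary, and $h_F$ differs from a Weil height $h_\cL\geq0$ by $O(\log(2+h_\cL))$. The second fact gives (3). By the first, the natural metric and a continuous metric $\|\cdot\|_0$ on $S^*$ differ at most by a power of $2+|\log\|f\|_0|$. Moreover $\|f\|_0\ge(2+\|y\|)^{-C}$, because a global section divided by $f$ is a polynomial in $y$. This gives (2).
\end{proof}

We fix a trivialization of $\cV$ on $U$. We also fix small concentric coordinate balls $\Omega'\Subset\Omega\Subset U(\C)$ around $x_0$, and view them as subsets of $\cD$.
\end{npar}

\subsection{The special points and their conjugates}

\begin{npar}{Construction}
If $\iota\colon M_\Z\to L$ satisfies $\iota^*Q=R^2q$, put $x_\iota=[\iota(\omega)]$. At this point $\iota$ is a morphism of Hodge structures, and $\iota(M_B)^\perp$ is the space of Hodge classes. So $x_\iota$ is algebraic. We call it a \emph{special point}, although it is a CM point only when $M$ has complex multiplication.

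\begin{prop}\label{prop:points}
For $R$ large and divisible by a fixed integer $R_0$, there is a set $\Sigma$ of at least $R^{(r+k)N-c_0}$ tuples $(\iota,u_1,\dots,u_k)$ such that:
\begin{enumerate}
\item $\iota^*Q=R^2q$, $\|\iota\|\le CR$ and $x_\iota\in\Omega'$, and distinct $\iota$ give distinct $x_\iota$;
\item $u_i\in L$ is orthogonal to $\iota(M_\Z)$, and $\|u_i\|\le R$;
\item $h(1:y(x_\iota))\le C\log R$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $D$ be the diagonal matrix with entries $1-\operatorname{sgn}(q_i)/R_0$. The form $q-D^*q$ is diagonal and positive definite, with entries $O(1/R_0)$. Let $a'$ be any integer matrix with $r$ columns and $N-r-2r(r+1)$ rows such that $\|a'\|\le cR$. For small $c$, the form $R^2(q-D^*q)(x)-\sum_i(a'x)_i^2$ has a diagonally dominant integer matrix. It is thus a combination of the $x_i^2$ and of one form $(x_i\pm x_j)^2$ for each $i<j$, with non-negative integer coefficients. By Lagrange's theorem it equals $\sum_i(a''x)_i^2$ for an integer matrix $a''$ with $2r(r+1)$ rows.

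Put $\iota=(RD,a',a'')$. Then $\iota^*Q=R^2q$, and $\iota/R$ is within $O(R_0^{-1/2})$ of the inclusion. So $x_\iota\in\Omega'$ if $R_0$ is large. The first component $RD\omega$ of $\iota(\omega)$ is fixed, so $x_\iota$ determines $\iota(\omega)$, hence $\iota$.

The scalar products of a vector of $\{0,\dots,R\}^N$ with the columns of $\iota$ take at most $CR^{2r}$ values. Taking differences, we find at least $cR^{N-2r}$ choices for each $u_i$. This gives the bound for $\#\Sigma$.

It remains to prove (3). Two vectors $a,b$ of the same non-zero norm are mapped one to the other by the reflection in $a-b$, or by the reflections in $a+b$ and in $b$. Apply this successively to the orthogonal basis of $M_\Z$, and correct the parity by a reflection fixing $M_B$. We see that $\iota/R$ extends to a product of an even number, at most $2r+2$, of reflections in vectors of $L$ of size at most $R^C$. Left multiplication by the product of these vectors in the Clifford algebra is an isogeny $A_{x_0}\to A_{x_\iota}$ of degree at most $R^C$. Hence $h_F(A_{x_\iota})\le C\log R$ by \cite{Fal83}, and Lemma \ref{lem:chart} (3) applies.
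\end{proof}
\end{npar}

\begin{npar}{Conjugates}
By Deligne's theorem, the maps $\iota$ and the classes $u_i$ are morphisms of motives $M\to V_{x_\iota}$ and $\mathbf 1\to V_{x_\iota}$. Let $K'$ be a finite extension of $K$ over which all of them are defined. For $\sigma\colon K'\to\C$, put
\begin{equation}\label{eq:v}
v_i=\iota_\sigma(\gamma_{\sigma,i})+u_{i,\sigma}\qquad(1\le i\le k).
\end{equation}
These are Betti classes at the point $\sigma(x_\iota)$. A lift of this point to $\cD$ turns them into elements of $V$.

A \emph{cell} is a pair $(\Pi,v)$, where $v\in V^k$ and $\Pi\subset\cD$ is a translate under $\operatorname{Spin}(V_\R)$ of one of finitely many fixed coordinate polydiscs. These polydiscs, chosen in the next proof, do not depend on $R$, and their doubles $2\Pi$ are relatively compact in $\cD$.

\begin{prop}\label{prop:cells}
For each $\sigma$ there is a family of at most $R^{kN+c_0}$ cells with the following property. For every element of $\Sigma$, the point $\sigma(x_\iota)$ has a lift $\tilde x\in\cD$ such that each point at Kobayashi distance at most $1$ from $\tilde x$ lies in $\Pi$, for some cell $(\Pi,v)$ of the family with $v$ given by \eqref{eq:v}.
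\end{prop}

\begin{proof}
Integrality can be checked in the \'etale realization. By \ref{par:lattice}, the $u_{i,\sigma}$ and the images under $\iota_\sigma$ of the chosen generators of $M_\sigma$ are therefore integral. The relations $\iota_\sigma^*Q=R^2q_\sigma$ and $Q(u_{i,\sigma})=Q(u_i)$ show that their Hodge norms are at most $CR$. So the $v_i$ are lattice vectors of Hodge norm at most $CR$. By Cramer's rule, $\iota(M_\Z)^\perp$ contains $N-r$ independent vectors of $L$ of size at most $CR^r$. Conjugating these too, we see that the lattice at $\sigma(x_\iota)$ has $N$ independent vectors of Hodge norm at most $CR^r$.

We now use reduction theory \cite[\S\S12--15]{Bor}. It provides a compact set $\mathcal K\subset\cD$ and finitely many bases of $V$, such that every point of $S_\sigma(\C)$ lifts to $a\mathcal K$ for some $a\in\operatorname{SO}(V_\R)$ of the form
$$a=\operatorname{diag}(a_1,a_2,1,\dots,1,a_2^{-1},a_1^{-1}),\qquad a_1\ge a_2\ge1,$$
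in one of these bases. After enlarging $\mathcal K$, we may take $a_1$ and $a_2$ to be powers of $2$. Cover the $1$-neighbourhood of $\mathcal K$ by finitely many polydiscs.

On $a\mathcal K$ the Hodge norm of a vector $w$ is comparable to $\|a^{-1}w\|$. For our points this forces $a_1\le CR^r$, which leaves $C(\log R)^2$ choices for $a$. For each of them there are at most $CR^Na_1a_2\le CR^{N+2r}$ lattice vectors of Hodge norm at most $CR$. Hence $C(\log R)^2R^{k(N+2r)}$ cells suffice.
\end{proof}
\end{npar}

\section{From the Product Formula to the Main Theorem}\label{sec:main}

\subsection{The interpolation problem}

\begin{npar}{Marked points, weight and index}
Let $\cX=U\times(\A^N)^m$ be the total space of $\cV^{\oplus m}$ over $U$, with coordinates $(y,X_1,\dots,X_m)$. Let $P_j=(b_j,\xi_j)$, $1\le j\le m$, be $R$-free. An element of $\Sigma$ defines a \emph{marked point} $p\in\cX(K')$ above $x_\iota$, by
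\begin{equation}\label{eq:marked}
X_j(p)=\iota_\dR(\xi_j)+\sum_{i=1}^kb_{ji}\,u_{i,\dR}.
\end{equation}
By freeness, $x_\iota$ and any single $X_j(p)$ determine the element of $\Sigma$.

Let $w_0\le\dots\le w_m$ be positive integers. The \emph{weight} of the monomial $y^\mu X^\alpha$ is $w_0|\mu|+w\cdot\alpha$, where $w\cdot\alpha=\sum_{j\ge1}w_j|\alpha_j|$. Let $\cO(\cX)_{\le H}$ be the span of the monomials of weight at most $H$.

Near $x\in U$ we use the coordinates $t_i=y_i-y_i(x)$, $i\le n$. Let $\Psi(t)$ be the matrix of horizontal sections of $\cV$ with $\Psi(0)=1$. The \emph{flat coordinates} at a marked point $p$ are $t$ and the $\Psi(t)^{-1}X_j-X_j(p)$. Give them the weights $w_0$ and $w_j$. Let $\Fil^a_p$ be the ideal of the completed local ring generated by their monomials of weight at least $a$. Its elements are said to have \emph{index} at least $a$.
\end{npar}

\begin{npar}{The Interpolation Theorem}
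The following geometric statement takes the place of Dyson's Lemma. It is proved in Section \ref{sec:interp}.

\begin{theorem}[Interpolation Theorem]\label{thm:interp}
There is a constant $C_1\ge1$, independent of $m$ and $R$, with the following property. Let $\theta>0$ satisfy
\begin{equation}\label{eq:cond}
C_1R^{r+k}\theta^m<1.
\end{equation}
Then there is $\lambda_0$, independent of the $P_j$ and the $w_j$, such that if $w_j\ge\lambda_0w_{j-1}$ for $1\le j\le m$, the map
$$\cO(\cX)_{\le H}\longrightarrow\bigoplus_{p}\widehat\cO_{\cX,p}/\Fil_p^{\theta H}$$
is surjective for arbitrarily large $H$.
\end{theorem}
\end{npar}

\subsection{Proof of the Main Theorem}

\begin{npar}{Choice of the parameters}
Choose $\eps\in(0,1)$ with $(r+k+\eps)/(r-\eps)<\kappa$. For $\eta>0$ put
$$\theta=e^{-(r+k+\eps)\eta},\qquad\rho=e^{-(k+2\eps)\eta}.$$
As $\eta\to0$, the ratio $(1-\theta)/(\rho-\theta)$ tends to $(r+k+\eps)/(r-\eps)$. We can thus fix $\eta$ so that
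\begin{equation}\label{eq:goal}
\kappa(\rho-\theta)>1-\theta.
\end{equation}
Fix $N$ with $\eps N\ge2c_0+1$, and make the choices of Section \ref{sec:special}. Let $m$ be large, let $R$ be the least multiple of $R_0$ above $e^{\eta m}$, and put $w_0=m^4$. Then \eqref{eq:cond} holds.

Suppose that $P_1,\dots,P_m$ violate the Main Theorem, with $\lambda$ large in terms of $m$. From now on $C$ denotes constants independent of $m$, of the $P_j$ and $w_j$, and of $H$. Constants written $C_m$ may depend on $m$ as well. The symbol $o(1)$ refers to $H\to\infty$, all else being fixed.
\end{npar}

\begin{npar}{The determinant}
Let $\Psi_j$ be the Taylor polynomial of $\Psi$ of degree $T_j=\lceil w_j/m^2\rceil$. Since $w_0T_j\ge w_j$, the coordinates $t$ and $\zeta_j=X_j-\Psi_j(t)X_j(p)$ define the same filtration as the flat coordinates. So the map in Theorem \ref{thm:interp} has the entries
\begin{equation}\label{eq:entry}
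\text{coefficient of $t^s\zeta^\beta$ in }\ y(t)^\mu\prod_{j=1}^m\big(\Psi_j(t)X_j(p)+\zeta_j\big)^{\alpha_j}.
\end{equation}
The rows are the triples $(p,s,\beta)$ with $w_0|s|+w\cdot\beta<\theta H$. Their number is
\begin{equation}\label{eq:J}
J=(1+o(1))\,\#\Sigma\,\frac{(\theta H)^{n+mN}}{(n+mN)!\,w_0^n\prod_{j\geq1}w_j^N}.
\end{equation}
By Theorem \ref{thm:interp}, some $J$ columns $(\mu,\alpha)$ give a non-zero minor $\Delta\in K'$.

The entry \eqref{eq:entry} is a homogeneous polynomial of degree $|\alpha_j|-|\beta_j|$ in $P_j$. Hence $\Delta$ is homogeneous in $P_j$, of degree $e_j=\sum_{\text{columns}}|\alpha_j|-\sum_{\text{rows}}|\beta_j|\ge0$. For a place $v$ of $K'$ put
$$\|\Delta\|_v=|\Delta|_v\prod_j\|P_j\|_v^{-e_j}.$$
To bound this quantity we may rescale the $P_j$ so that $\|P_j\|_v=1$. The mean of $w\cdot\beta$ over the rows is $(1+o(1))\,\theta H\,mN/(n+mN+1)$. The Product Formula therefore gives
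\begin{equation}\label{eq:lower}
\sum_vn_v\log\|\Delta\|_v=-\sum_je_jh(P_j)\ge-JH\Big(1-\theta+\frac Cm+o(1)\Big).
\end{equation}
\end{npar}

\begin{npar}{Upper bounds and conclusion}
In Sections \ref{sec:finite} and \ref{sec:arch} we prove the following two estimates.

\begin{prop}\label{prop:finite}
We have $\displaystyle\sum_{v\nmid\infty}n_v\log\|\Delta\|_v\le JH\Big(\frac Cm+\frac{C_m}{w_1}\Big)$.
\end{prop}

\begin{prop}\label{prop:arch}
We have
$$\sum_{v\mid\infty}n_v\log\|\Delta\|_v\le JH\Big(-\kappa(\rho-\theta)+\frac Cm+\frac{C_m}{w_1}+o(1)\Big).$$
\end{prop}

Comparing them with \eqref{eq:lower} and letting $H\to\infty$, we find
$$\kappa(\rho-\theta)\le1-\theta+\frac Cm+\frac{C_m}{\lambda}.$$
If first $m$ and then $\lambda$ are large enough, this contradicts \eqref{eq:goal}. \qed
\end{npar}

\section{Upper bound at the finite places}\label{sec:finite}

\subsection{Size of the horizontal sections}
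Write $\ell_T$ for the least common multiple of $1,\dots,T$. We have $\log\ell_T\le2T$.

\begin{lem}\label{lem:size}
There are a constant $C$ and numbers $c_v\ge1$, which depend only on the place of $\Q$ below $v$ and are almost all equal to $1$, with the following property. For $x\in U(K')$ put $B_v(x)=c_v\max\{1,\|y(x)\|_v\}^C$.
\begin{enumerate}
\item If $v$ is finite, the coefficient of $t^s$ has norm at most $B_v(x)^{1+|s|}$ in $y(t)$, and at most $B_v(x)^{|s|}|\ell_{|s|}|_v^{-2}$ in $\Psi(t)$.
\item If $v$ is archimedean, $y(t)$ and $\Psi(t)$ are holomorphic for $\|t\|\le B_v(x)^{-1}$. On this polydisc $\|\Psi\|\le2$ and $\|f\|\ge B_v(x)^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
The partial derivatives of $y$ are fixed polynomials in $y$. Those of $\Psi$ are the products of $\Psi$ with fixed matrices of such polynomials. So (2) follows from Cauchy's existence theorem and Lemma \ref{lem:chart} (2).

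For the same reason, when $s\neq0$, the product of $s!$ with a coefficient of $t^s$ is the value at $y(x)$ of a polynomial of degree at most $C|s|$. Its coefficients have denominators dividing the $|s|$-th power of a fixed integer. Since $|s!|_v\geq p^{-|s|}$ for $v\mid p$, this proves (1) above any given finite set of primes.

After excluding such a set, all our data extend to a smooth model of $U$ over an unramified base. We may assume that the graded ring of the filtration by the degree in $y$ is flat over this base. An integral function of degree at most $C|s|$ is then given by an integral polynomial of that degree. So it suffices to show that the coefficients of $y(t)$ are integral, and that those of $\Psi(t)$ have denominators dividing $\ell_{|s|}^2$. We can check this when $x$ is a $W(\overline{\mathbf F}_p)$-point. The first assertion holds because the coordinates are \'etale.

For the second we use Dwork's trick. Let $\Xi(t)$ be the matrix of horizontal sections of $H^1_\dR(A)$ with $\Xi(0)=1$. For the lift $t\mapsto t^p$, the crystalline Frobenius has a matrix $F(t)$ such that $F$ and $pF^{-1}$ are integral and
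$$\Xi(t)=F(t)\,\Xi^{\mathrm{Frob}}(t^p)\,F(0)^{-1}.$$
The coefficients of $\Xi$ of degree less than $p$ are integral. By induction, those of degree less than $p^{i+1}$ have valuation at least $-i$. So the denominator of the coefficient of $t^s$ divides $\ell_{|s|}$. The polarization gives the same bound for the dual connection. We conclude because $\cV$ is a horizontal direct summand of $\End H^1_\dR(A)$.
\end{proof}

Let $\mathsf b_v$ be the mean of $\log B_v(x_\iota)$ over $\Sigma$. By Proposition \ref{prop:points} (3),
\begin{equation}\label{eq:b}
\sum_vn_v\mathsf b_v\le C\log R\le Cm.
\end{equation}

\subsection{Proof of Proposition \ref{prop:finite}}
Let $v$ be finite and $\|P_j\|_v=1$. Let $A_v\ge1$ bound the entries of all the $\iota_\dR$ and $u_{i,\dR}$. We can take $\sum n_v\log A_v\le C_m$. We have $|\mu|,|s|\le H/m^4$ and $\sum_j|\alpha_j|T_j\le2H/m^2$. By Lemma \ref{lem:size}, the entry \eqref{eq:entry} has absolute value at most
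$$B_v(x_\iota)^{4H/m^2}A_v^{H/w_1}\prod_j|\ell_{T_j}|_v^{-2|\alpha_j|}.$$
The first two factors depend only on the row, and the last only on the column. So we may multiply them over the rows and the columns to bound $\|\Delta\|_v$. Summing over $v$ and using \eqref{eq:b}, we get
$$\sum_{v\nmid\infty}n_v\log\|\Delta\|_v\le J\Big(\frac{4H}{m^2}\,Cm+\frac{C_mH}{w_1}+\frac{8H}{m^2}\Big).$$
This proves the proposition. \qed

\section{Upper bound at the archimedean places}\label{sec:arch}

Fix $\sigma\colon K'\to\C$ and assume $\|\sigma(P_j)\|=1$. By \eqref{eq:b}, Proposition \ref{prop:arch} follows from the estimate
\begin{equation}\label{eq:arch}
\frac{\log\|\Delta\|_\sigma}{JH}\le-\kappa_\sigma(\rho-\theta)+\frac Cm+\frac{C\mathsf b_\sigma}{m^4}+\frac{C_m}{w_1}+o(1).
\end{equation}

\subsection{From jets to values}
Express the row $(p,s,\beta)$ by Cauchy's formula on the torus
$$|t_i|=\frac{e^{-\kappa_\sigma m^2}}{2B_\sigma(x_\iota)},\qquad|\zeta_{j,i}|=e^{-\kappa_\sigma w_j}.$$
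Let $F_1,\dots,F_J$ be the monomials of the chosen columns. Since $|s|\le H/m^4$ and $w\cdot\beta\le\theta H$, multilinearity gives
\begin{equation}\label{eq:Cauchy}
\log\|\Delta\|_\sigma\le JH\Big(\kappa_\sigma\theta+\frac C{m^2}+\frac{\mathsf b_\sigma}{m^4}\Big)+\log|\det(F_a(z_b))|,
\end{equation}
for some points $z_1,\dots,z_J\in\cX_\sigma(\C)$, one on the torus of each row.

Consider such a point $z_b$. By Lemma \ref{lem:size} (2) and the Schwarz--Pick lemma, its base point lifts to a point within distance $1$ of the lift $\tilde x$ of Proposition \ref{prop:cells}. We can thus assign to $z_b$ a cell $(\Pi,v)$ of that proposition. Over $\cD$, identify $\cV$ horizontally with $V_\C$, and write
$$X_j=\sum_i\sigma(b_{ji})v_i+\chi_j.$$
By \eqref{eq:v} and \eqref{eq:marked}, the value of $\chi_j$ at $z_b$ is the sum of
$$\iota_\sigma\Big(\sigma(\xi_j)-\sum_i\sigma(b_{ji})\gamma_{\sigma,i}\Big)$$
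and of the images of $\zeta_j$ and $(\Psi_j-\Psi)(t)X_j(p)$. On the torus, Cauchy's inequalities give $\|\Psi_j-\Psi\|\le2^{n+1}e^{-\kappa_\sigma m^2T_j}$. Using $\prox_\sigma(P_j)\geq\kappa_\sigma w_j$, we obtain
\begin{equation}\label{eq:chi}
\|\chi_j(z_b)\|\le C'e^{-\kappa_\sigma w_j},
\end{equation}
where $C'\geq1$ is a constant of type $C_m$.

\subsection{Taylor expansion on the cells}
Multiplied by a fixed power of $f$, the coordinates of $\cV$ become regular on $S$. So for $\ell=\lceil2H/m^4\rceil$ and $w_1$ large, all the $f^\ell F_a$ are regular on the total space of $\cV^{\oplus m}$ over $S$. The metrized bundle $\cL$ is homogeneous on $\cD$. It thus has on each $2\Pi$ a holomorphic frame whose norm lies between $C^{-1}$ and $C$.

In this frame $f^\ell F_a$ is a holomorphic function of the coordinate $\tau$ of $2\Pi$, and a polynomial in $\chi$. Here $\Pi=\{\|\tau\|<1\}$. By Lemma \ref{lem:chart} (2), for $\|\chi_j\|\le C'$ this function is bounded by
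$$\mathcal B=\exp\big(CH/m^4+C_mH/w_1\big).$$
By \eqref{eq:chi}, its Taylor term in $\tau^g\chi^\nu$ is at most $\mathcal B\,2^{-|g|}e^{-\kappa_\sigma w\cdot\nu}$ at each point $z_b$ assigned to the cell.

Call a term \emph{low} if $|g|<3\kappa_\sigma H$ and $w\cdot\nu<\rho H$. Write the matrix $((f^\ell F_a)(z_b))$ as $E'+E''$, where $E'$ collects the low terms. The entries of $E'$ are at most $\mathcal Be^{o(H)}$. Those of $E''$ are at most $\mathcal Be^{-\kappa_\sigma\rho H+o(H)}$.

Each low term on each cell contributes a matrix of rank at most one to $E'$. Hence
$$\operatorname{rk}E'\le R^{kN+c_0}(CH)^n\frac{(\rho H)^{mN}}{(mN)!\prod_{j\ge1}w_j^N}$$
for large $H$. We compare this with \eqref{eq:J}, using $(\rho/\theta)^m\le R^{r-\eps}$ and $\#\Sigma\ge R^{(r+k)N-c_0}$. For large $m$,
$$\frac{\operatorname{rk}E'}J\le Cm^{5n}R^{2c_0-\eps N}\le\frac{Cm^{5n}}R\le\frac1m.$$
Expand $\det(E'+E'')$ by multilinearity in the rows. A non-zero term takes at most $J/m$ rows from $E'$, so
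$$|\det(E'+E'')|\le2^JJ!\,\big(\mathcal Be^{o(H)}\big)^Je^{-\kappa_\sigma\rho HJ(1-1/m)}.$$
Here $\log J=o(H)$. Finally, by Lemma \ref{lem:size} (2), removing the factor $f^\ell$ costs at most $(CB_\sigma(x_\iota))^\ell$ in each row. Together with \eqref{eq:Cauchy}, this proves \eqref{eq:arch}. \qed

\section{Interpolation}\label{sec:interp}

In this section we work over $\C$, through the inclusion $\overline K\subset\C$. Over $\Omega$ we identify $\cX$ horizontally with $\Omega\times V_\C^m$. Then $X_j(p)=\iota(\xi_j)+\sum_ib_{ji}u_i$, where $\xi_j$ is a non-zero element of $M_B\otimes\C$. Degrees of subvarieties of $\cX$ are taken in $\A^{l+mN}$.

\subsection{Two consequences of B\'ezout's theorem}

\begin{lem}\label{lem:grid}
Let $\Phi\subset\A^N$ be irreducible of dimension $d$, and let $A_1,\dots,A_N\subset\C$ have at most $a$ elements each. Then $\sum_{z\in A_1\times\dots\times A_N}\mult_z\Phi\le a^d\deg\Phi$.
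\end{lem}

\begin{proof}
Take $d$ general linear combinations of the polynomials $\prod_{c\in A_i}(z_i-c)$. They cut $\Phi$ in finitely many points, with intersection number at least $\mult_z\Phi$ at each point $z$ of the grid.
\end{proof}

\begin{lem}[cf. \cite{Phi,Fal91}]\label{lem:Bezout}
Let $\overline Z$ be a projective variety, and consider a linear system in a nef class $\mathcal N$, with base ideal $I$. Let $Z'$ be a component of the base locus, of codimension $c$, not contained in the singular locus of $\overline Z$. For every product $\mathcal E$ of $\dim Z'$ nef classes,
$$\operatorname{length}(\cO_{\overline Z,Z'}/I)\ (\mathcal E\cdot Z')\le\mathcal E\cdot\mathcal N^c\cdot\overline Z.$$
\end{lem}

\begin{proof}
Start from the cycle $\overline Z$ and repeat the following step $c$ times. Discard the components contained in the base locus, and intersect the others with a general member of the system. No discarded component contains $Z'$. So the final coefficient of $Z'$ is the colength of a regular sequence contained in $I$. Discarding components does not increase intersection numbers with nef classes.
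\end{proof}

\subsection{Split subvarieties}

\begin{npar}{Definition and local structure}
The connection decomposes each tangent space of $\cX$ as $\mathcal T_0\oplus\dots\oplus\mathcal T_m$. Here $\mathcal T_0$ is horizontal, and $\mathcal T_j$ is tangent to the $j$-th copy of $\A^N$.

\begin{deff}
An irreducible closed subvariety $Z\subset\cX$ is \emph{split}, of type $d=(d_0,\dots,d_m)$, if its tangent space at a general point is a sum of subspaces of the $\mathcal T_j$, of dimensions $d_j$.
\end{deff}

Let $Z$ be split, and let $Y\subset U$ be the closure of its projection. The horizontal lifts of vector fields on the smooth locus $Y_{\mathrm{sm}}$ are tangent to $Z$. So $Z$ is invariant under parallel transport over $Y_{\mathrm{sm}}$. By comparing dimensions, we see that each component of a fibre over $Y_{\mathrm{sm}}$ is the product of the closures of its projections.

Let $Y_\nu$ be the irreducible analytic components of $Y\cap\Omega$. Taking closures, we find that over $\Omega$ the variety $Z$ is a locally finite union of \emph{pieces}
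$$Y_\nu\times\Phi_1\times\dots\times\Phi_m,$$
with $\Phi_j\subset V_\C$ irreducible and algebraic of dimension $d_j$. Let $\delta(Z)=\deg_dZ$ be the multidegree of index $d$ of the closure of $Z$ in $\PP^l\times(\PP^N)^m$. For each $\nu$,
\begin{equation}\label{eq:delta}
\delta(Z)=\deg Y\sum_{\text{pieces over }Y_\nu}\ \prod_j\deg\Phi_j.
\end{equation}

The next lemma is a form of the Fuchs relation, used as in \cite{BB}.

\begin{lem}\label{lem:Fuchs}
The degree of a split subvariety $Z$ is bounded in terms of $m$ and $\delta(Z)$.
\end{lem}

\begin{proof}
By \eqref{eq:delta}, $Y$ and the fibres over $Y_{\mathrm{sm}}$ have bounded degree. We may assume $\dim Y>0$. The Chow forms of the fibres span a horizontal line subbundle of a tensor construction on $\cV\oplus\cO$ of bounded order.

Fix a smooth compactification of $U$, with normal crossing boundary, which maps to $\PP^l$. The level is neat, so the local monodromies are unipotent. Deligne's canonical extension \cite[II.5]{Del70} thus commutes with tensor operations and with pull-back to curves. On this extension our coordinates of $\cV$ have poles bounded by a fixed multiple of the hyperplane at infinity.

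Now pull back to the smooth completion of a general linear section of $Y$ of dimension one. The horizontal line subbundle extends to a subbundle on which the connection has zero residues, hence to one of degree $0$. So the ratios of the coefficients of the Chow form have bounded degree on this curve. It follows that their polar divisors on the normalization of $\overline Y$ have bounded degree. Taking characteristic polynomials for a finite linear projection $Y\to\A^{d_0}$, we see that the graphs of these ratios have bounded degree. Hence so does $Z$.
\end{proof}
\end{npar}

\begin{npar}{Marked points on a split subvariety}
Hodge theory enters through the following lemma. It says that a piece lying over many special points has large fibres.

\begin{lem}\label{lem:orbit}
Suppose that the piece $Y_\nu\times\prod\Phi_j$ contains a marked point, and put $\phi=\min_{j\ge1}d_j$. If $\phi=0$, then $Y$ is a point. In general, $Y_\nu$ contains at most $(CR^r)^\phi$ of the points $x_\iota$ coming from $\Sigma$.
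\end{lem}

\begin{proof}
We may assume $\dim Y>0$. Let $G\subset\operatorname{SO}(V)$ be the connected algebraic monodromy group of a resolution of $Y$, with base point over $Y_\nu$. It preserves each $\Phi_j$. We use the following consequences of the theorem of the fixed part \cite[4.2]{Del71}, \cite{And92}, \cite[\S3]{Moo}. The group $G$ is semisimple and defined over $\Q$. Its Lie algebra $\mathfrak g$ is a sub-Hodge structure of $\End V$ at each point of $Y_\nu$. Finally, $Y_\nu$ lies in a single orbit of $G(\C)$.

Let the marked point lie over $x_\iota$, and put $\omega'=\iota(\omega)$. The Hodge cocharacter at $x_\iota$ normalizes $G$, so it preserves each isotypic component of $V_\C$. The parabolic subalgebra $F^0\mathfrak g_\C$ stabilizes the line $\C\omega'$. Hence $\omega'$ is a highest weight vector of an irreducible subrepresentation $W\subset V_\C$. This representation is non-trivial, since $\dim Y>0$.

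The orbit $G\omega'$ is the cone over the unique closed orbit in $\PP(W)$. It has the least dimension among the non-zero orbits in $W$. Its closure is defined by linear and quadratic equations, so it has degree at most $2^N$.

Write $V_\C=V'\oplus V''$, where $V'$ is the sum of the isotypic components of the Galois conjugates of $W$, and $V''$ is the sum of the other components. Both summands are defined over $\Q$ and are sub-Hodge structures. As $\omega'\in V'$, the summand $V''$ has type $(0,0)$, so it is orthogonal to $\iota(M_B)$. Since $\xi_j\ne0$, it follows that $X_j(p)\notin V''$.

Thus some equivariant linear map sends $X_j(p)$ to a non-zero vector in a conjugate of $W$. The least dimension of a non-zero orbit is invariant under conjugation. Therefore, for all $j\geq1$,
$$d_j\ge\dim G\,X_j(p)\ge\dim G\omega'\ge1.$$
If $x_{\iota'}\in Y_\nu$, then $\iota'(\omega)$ lies in $G\omega'$. Its coordinates belong to a set of at most $CR^r$ numbers, and it determines $\iota'$. We conclude by Lemma \ref{lem:grid}.
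\end{proof}

\begin{prop}\label{prop:aux}
There is $C_1\ge1$, independent of $m$ and $R$, with the following property. Let $\theta_2>0$ satisfy \eqref{eq:cond}, and let $Z$ be split of dimension $e\ge1$. For large $H$ there is $F\in\cO(\cX)_{\le H}$ which is non-zero on $Z$ and such that, for each marked point $p$ and each piece through $p$, the function $F$ lies in the sum of $\Fil_p^{\theta_2H}$ and the ideal of the piece.
\end{prop}

\begin{proof}
Put $\mathsf v=H^e/(e!\prod_{j\geq0}w_j^{d_j})$. Choose $d_j$ general linear forms in the $j$-th block of variables, the block $0$ being $y$. They generate a subfield of $\C(Z)$ of index $\delta(Z)$. Multiplying their monomials by a basis of the extension made of polynomials, we see that $\cO(\cX)_{\le H}$ restricts to a space of dimension at least $(\delta(Z)+o(1))\mathsf v$ on $Z$.

By the Hilbert--Samuel formula for each factor of a piece, the number of conditions is at most $(\theta_2^e\,\mathsf n+o(1))\mathsf v$, where
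$$\mathsf n=\sum_p\ \sum_{\text{pieces}\,\ni\,p}\mult_{x_\iota}Y_\nu\prod_j\mult_{X_j(p)}\Phi_j.$$
We must show that $\theta_2^e\,\mathsf n<\delta(Z)$. We may assume $\mathsf n>0$. Choose $j_0\geq1$ with $d_{j_0}=\phi$.

If $\phi=0$, then $Y$ is a point, and $Z$ is a single product in which $\Phi_{j_0}$ is a point. It contains only one marked point. So $\mathsf n\le\delta(Z)$, which suffices since $\theta_2<1$.

Let $\phi\ge1$. For $j\ne j_0$, bound the multiplicity of $\Phi_j$ by its degree. For fixed $\iota$, the vectors $X_{j_0}(p)$ are distinct and lie in a grid whose sides have at most $(2R+1)^k$ elements. By Lemma \ref{lem:grid}, their multiplicities on $\Phi_{j_0}$ add up to at most $(2R+1)^{k\phi}\deg\Phi_{j_0}$. Lemma \ref{lem:orbit} bounds the number of $\iota$ for a given piece. Finally,
$$\sum_\nu\max_{x\in\Omega'}\mult_xY_\nu\le C\operatorname{vol}(Y\cap\Omega)\le C\deg Y$$
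by the theorems of Lelong and Wirtinger. With \eqref{eq:delta} these bounds give $\mathsf n\le(C_1R^{r+k})^\phi\delta(Z)$, for a constant $C_1$ independent of $m$ and $R$. We conclude by \eqref{eq:cond}, since $e\ge m\phi$.
\end{proof}
\end{npar}

\subsection{The inequality for curves}
Let $\cC\subset\cX$ be an irreducible curve, and let $z$ run over the points of its smooth projective model. Write $w(g)$ for the weight of a coordinate $g$. Put
$$\deg_w\cC=\sum_z\max\Big\{0,\max_g\frac{-\ord_zg}{w(g)}\Big\},\qquad\mult_w\cC=\sum_p\sum_{z\mapsto p}\min_g\frac{\ord_zg}{w(g)}.$$
In the first sum $g$ runs over the coordinates of $\cX$. In the second it runs over the flat coordinates at the marked point $p$. A function of weight at most $H$ which does not vanish identically on $\cC$ has at most $H\deg_w\cC$ zeros on it.

\begin{prop}\label{prop:curve}
Let $\theta_1$ satisfy \eqref{eq:cond}. There is $\lambda_0$, independent of the $P_j$, such that if $w_j\ge\lambda_0w_{j-1}$ for all $j$, then $\theta_1\mult_w\cC\le\deg_w\cC$ for every $\cC$.
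\end{prop}

\begin{proof}
Fix $\theta_2>\theta_1$ satisfying \eqref{eq:cond}. Suppose that $\cC$ violates the inequality and lies in a split subvariety $Z$, of type $d$, dimension $e$ and degree at most $D$. In this proof ``bounded'' means bounded in terms of $D,m,\theta_1,\theta_2$. We show that, if $\lambda_0$ exceeds a bounded number, then $\cC$ lies in a split subvariety $Z'\subsetneq Z$ of bounded degree. Starting from $Z=\cX$, this gives a contradiction after at most $\dim\cX$ steps.

\emph{Step 1: singular points.} Let $Z_j\subset U\times\A^N$ be the closure of the $j$-th projection of $Z$. Call a point of $Z$ regular if its images in $Y$ and in all the $Z_j$ are smooth points. Near such a point, $Z$ is a product of manifolds in flat coordinates.

The other points form a proper closed subset of bounded degree. Its components are split. Indeed, the description by pieces holds over any small ball of $U$. The part of $Z$ over the singular locus of $Y$ is obtained by shrinking the first factor of each piece. Over $Y_{\mathrm{sm}}$, the singular locus of $Z_j$ is invariant under parallel transport, and its preimage is obtained by shrinking the factor $\Phi_j$. We may therefore assume that $\cC$ contains a regular point.

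\emph{Step 2: derivations.} The ideals of $Y$ and of the $Z_j$ have generators of bounded degree. Jacobian minors of these generators give two kinds of vector fields on $\cX$, tangent to $Z$ and with coefficients of bounded degree. Those of type $0$ are horizontal lifts of vector fields on $U$ tangent to $Y$. Those of type $j\ge1$ have the form $\sum_ig_i(y,X_j)\,\partial/\partial X_{j,i}$. At a regular point, the fields of type $j$ span $TZ\cap\mathcal T_j$.

We give a field of type $j$ the weight $w_j$. It raises the weight of a polynomial by at most $c_1w_j$, with $c_1$ bounded. It lowers the index by at most $w_j$, and it preserves the ideal of each piece.

Choose $\eps_1>0$, with bounded inverse, such that $c_1\eps_1\le1$ and $\theta_2-\eps_1\ge\theta_1(1+c_1\eps_1)$. Take $F$ as in Proposition \ref{prop:aux}, with $H$ divisible by all the $w_j$. Apply to $F$ a word in our fields of weight at most $\eps_1H$. The result has weight at most $(1+c_1\eps_1)H$, and its number of zeros on $\cC$ is at least
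$$(\theta_2-\eps_1)H\mult_w\cC>(1+c_1\eps_1)H\deg_w\cC.$$
So it vanishes on $\cC$.

For $0\le i\le e$, let $I_i\subset\cO(Z)$ be the ideal generated by the images of $F$ under the words of weight at most $i\eps_1H/e$. Consider the largest dimension of a component of the zero set of $I_i$ containing $\cC$. It is non-increasing in $i$ and lies between $1$ and $e-1$. So for some $i$, the zero sets of $I_i$ and $I_{i+1}$ have a common component $Z'\supset\cC$. Let $c\ge1$ be its codimension in $Z$.

\emph{Step 3: multiplicity.} Let $T'\subset T$ be the tangent spaces of $Z'$ and $Z$ at a general point of $Z'$, which is a regular point of $Z$. Choose fields $\partial_1,\dots,\partial_c$ giving a basis of $T/T'$, with as many as possible of type $0$, then of type $1$, and so on. Let $a_j$ be the number of those of type $j$. With the subscript $\le j$ denoting a partial sum,
$$a_{\le j}=d_{\le j}-\dim(T'\cap\mathcal T_{\le j}).$$

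Choose $z_1,\dots,z_c$ in the maximal ideal $\mathfrak m$ of $\cO_{Z,Z'}$, dual to the $\partial$'s modulo $\mathfrak m$. An ordered monomial $\partial^\alpha$ of weight at most $\eps_1H/e$ maps $I_i$ into $\mathfrak m$. For $|\alpha|\le|\beta|$, the class of $\partial^\alpha z^\beta$ modulo $\mathfrak m$ is $\alpha!$ if $\alpha=\beta$, and $0$ otherwise. Imposing the conditions $\partial^\alpha g\in\mathfrak m$ one at a time, by increasing $|\alpha|$, thus gives a strictly decreasing chain of ideals containing $I_i$. Writing $w^a=\prod_jw_j^{a_j}$, we deduce that
$$\operatorname{length}(\cO_{Z,Z'}/I_i)\ge\frac{(\eps_1H/e)^c}{c!\,w^a}.$$

\emph{Step 4: B\'ezout's theorem.} Let $\pr_{\le j}$ be the projection onto $\mathcal T_{\le j}$. Define $d'$ by $d'_{\le j}=\dim\pr_{\le j}T'$. This is the dimension of the image of $Z'$ in the blocks $0,\dots,j$, so $\deg_{d'}Z'\ge1$.

The generators of $I_i$ have multidegree at most $(2H/w_0,\dots,2H/w_m)$. By Lemma \ref{lem:Bezout},
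$$\operatorname{length}(\cO_{Z,Z'}/I_i)\,\deg_{d'}Z'\le c!\,(2H)^c\sum_{|b|=c}w^{-b}\deg_{d'+b}Z.$$
The multidegrees of $Z$ are bounded. If $\deg_{d'+b}Z\ne0$, then $b_{\le j}\le d_{\le j}-d'_{\le j}$ for all $j$, because the image of $Z$ in the blocks $0,\dots,j$ has dimension $d_{\le j}$. Moreover $w^{a-b}=\prod_{j<m}(w_j/w_{j+1})^{a_{\le j}-b_{\le j}}$. Hence, with $c_2$ bounded,
$$1\le\deg_{d'}Z'\le c_2\prod_{j=0}^{m-1}\Big(\frac{w_j}{w_{j+1}}\Big)^{\dim\pr_{\le j}T'-\dim(T'\cap\mathcal T_{\le j})}.$$
The exponents are non-negative integers. If $\lambda_0>c_2$, they all vanish. Then $T'$ is stable under every $\pr_{\le j}$, so $Z'$ is split of type $d'$, and $\delta(Z')\le c_2$. By Lemma \ref{lem:Fuchs}, its degree is bounded.
\end{proof}

\subsection{Proof of the Interpolation Theorem}
Choose a rational number $\theta_1>\theta$ satisfying \eqref{eq:cond}, and take $\lambda_0$ from Proposition \ref{prop:curve}. Let $H_0$ be so divisible that $H_0$ and $\theta_1H_0$ are multiples of all the $w_j$, and that the ring $\bigoplus_i\cO(\cX)_{\le iH_0}$ is generated in degree one. The $\operatorname{Proj}$ of this ring is a compactification $\overline\cX$ of $\cX$. The bundle $\cO(1)$ has degree $H_0\deg_w\cC$ on the closure of a curve $\cC\subset\cX$.

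Let $\mathfrak a$ be the ideal sheaf given by $\Fil_p^{\theta_1H_0}$ at the marked points and trivial elsewhere. Let $E$ be the exceptional divisor of its blow-up, and let $\mathcal H$ be the pull-back of $\cO(1)$. On the strict transform of $\cC$, the divisor $E$ has degree $\theta_1H_0\mult_w\cC$. By Proposition \ref{prop:curve}, $\mathcal H-E$ has non-negative degree on these curves. It also has non-negative degree on the curves at infinity and on the contracted curves. Hence it is nef.

Since $a\mathcal H-E$ is ample for large $a$, the class $a\mathcal H-bE$ is ample for all integers $a>b>0$. Choose them with $b\theta_1\ge a\theta$. Serre's vanishing theorem and \cite[Lemma 5.4.24]{Laz} give
$$H^1\big(\overline\cX,\cO(ia)\otimes\mathfrak a^{ib}\big)=0\qquad\text{for large }i.$$
Put $H=iaH_0$. For large $i$, the space of global sections of $\cO(ia)$ is $\cO(\cX)_{\le H}$, which therefore surjects onto $\cO/\mathfrak a^{ib}$. As $\mathfrak a^{ib}\subset\Fil_p^{\theta H}$ at each marked point, Theorem \ref{thm:interp} follows. \qed

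\end{document}
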